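\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.7cm]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainagain}{Theorem \ref{main}$'$}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\newcommand\HH{\mathbf{H}}
\newcommand\II{\mathbf{I}}
\newcommand\PP{\mathbb{P}}
\newcommand\EE{\mathbb{E}}
\newcommand\FF{\mathbb{F}}
\newcommand\CC{\mathcal{C}}
\newcommand\cS{\mathcal{S}}
\newcommand\eps{\varepsilon}
\newcommand\step[1]{\smallskip\noindent\emph{#1}}

\begin{document}
\title[Marton's conjecture: the solvable case]{Marton's conjecture: the solvable case, and powers of a finite group}
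\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the polynomial Freiman--Ruzsa conjecture for solvable groups of bounded exponent and derived length, and for the direct powers $F^n$ of an arbitrary finite group $F$. In such a group, a set $A$ with $|A\cdot A|\leq K|A|$ is covered by $K^C$ cosets of a subgroup with at most $|A|$ elements. The abelian case is a theorem of Gowers, Green, Manners and Tao.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the description of \emph{approximate groups} with losses that are only polynomial in the approximation parameter. Background may be found in the survey \cite{bgt-survey}. We use the following form of Tao's definition \cite{tao-product}.

\begin{definition}[Approximate groups]
A finite subset $A$ of a group is a $K$-approximate group if $1\in A=A^{-1}$ and $A\cdot A$ is covered by at most $K$ left translates of $A$.
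\end{definition}

\textsc{Groups of bounded exponent.} A group of bounded exponent has no long progressions, and one expects its approximate subgroups to be close to genuine subgroups. Hrushovski \cite{hrushovski} proved this in a qualitative form. We quote the version in \cite[Theorem 6.15]{bgt}.

\begin{theorem}[Hrushovski; Breuillard, Green and Tao]\label{qual}
Let $A$ be a $K$-approximate subgroup of a group of exponent $m$. Then $A$ is covered by $O_{K,m}(1)$ left cosets of a subgroup contained in $A^4$.
\end{theorem}

For abelian groups Marton conjectured that polynomially many cosets of a subgroup of size at most $|A|$ suffice. This became known as the polynomial Freiman--Ruzsa conjecture, and it was proved in \cite{ggmt1,ggmt2}.

\begin{theorem}[Gowers, Green, Manners and Tao]\label{ggmt}
Let $A$ be a finite nonempty subset of an abelian group of exponent $m$, with $|A+A|\leq K|A|$. Then $A$ is covered by $(2K)^{O(m^3)}$ cosets of a subgroup of size at most $|A|$.
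\end{theorem}

Our purpose is to extend this to nonabelian groups. Let $\ell,m$ be positive integers and let $F$ be a finite group. Say that $G$ has \emph{type $(\ell,m,F)$} if it has a normal subgroup $G_0$, solvable of derived length at most $\ell$ and of exponent dividing $m$, such that $G/G_0$ embeds in a direct power of $F$.

\begin{theorem}\label{main}
Let $G$ have type $(\ell,m,F)$, let $K\geq2$, and let $A\subseteq G$ be a finite nonempty set with $|A\cdot A|\leq K|A|$. Then $A$ is covered by at most $K^C$ left cosets of a subgroup $H\leq G$ with $|H|\leq|A|$. Here $C$ depends only on $\ell$, $m$ and $F$.
\end{theorem}

\emph{Remarks.} The theorem applies to the groups $F^n$, with $C$ independent of $n$; the case $F=\mathbb{Z}/2\mathbb{Z}$ is the result of \cite{ggmt1}. It also applies to all solvable groups of given exponent and derived length, such as the unitriangular matrices of a given size over any ring of a given positive characteristic.

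For solvable groups of bounded derived length Tao \cite{tao-solvable} proved a Freiman theorem which needs no assumption on the exponent, but has very weak bounds. For nilpotent groups of bounded step Tointon \cite{tointon} obtained quasi-polynomial bounds. Polynomial bounds for solvable linear groups of bounded dimension are due to Breuillard and Green \cite{bg} over $\mathbb{C}$ and to Gill and Helfgott \cite{gill-helfgott} over $\FF_p$; see \cite{emps} for general linear groups. Those results describe $A$ up to a nilpotent section, and so give no polynomial information inside nilpotent groups. Jing, Kong and Roy \cite{jkr} bound the size of the whole group $\langle A\rangle$ when $A$ has small tripling in a $2$-step nilpotent group of bounded exponent; for that problem the answer is exponential in $K$. We know of no earlier proof of Theorem \ref{main} for metabelian groups, or for the powers of a nonabelian simple group.

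Some condition on the exponent is necessary, as intervals in $\mathbb{Z}/p\mathbb{Z}$ show. We do not know whether $C$ can be made to depend on the exponent alone. The value our proof gives is enormous.

\begin{corollary}\label{homs}
Let $G_1,G_2$ be finite groups of type $(\ell,m,F)$, let $K\geq 2$, and suppose that $f:G_1\to G_2$ satisfies $f(xy)=f(x)f(y)$ for at least $|G_1|^2/K$ pairs $(x,y)$. Then there are subgroups $L\leq G_1$ and $H_0\lhd H_1\leq G_2$ with $|H_0|\leq K^C$, a homomorphism $\theta:L\to H_1/H_0$, and $a\in G_1$, $b\in G_2$, such that $f(ax)\in b\,\theta(x)$ for at least $K^{-C}|G_1|$ elements $x\in L$. Here $C=C(\ell,m,F)$.
\end{corollary}

\emph{Remarks.} One cannot dispense with $H_0$: take $G_2$ extraspecial, $G_1$ its quotient by the centre, and $f$ a section.

The entropy argument of \cite{ggmt1,ggmt2} depends on addition being a homomorphism, and we use it only inside abelian sections. In the group $G$ itself we show that a $K$-approximate group is polynomially close to a $K^{1/2}$-approximate group, and then iterate. That statement is proved by induction along a normal series, with the help of a pigeonhole argument of Sanders \cite{sanders} and the sifting argument of Kelley and Meka \cite{kelley-meka}.

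\section{Preliminaries on approximate groups and entropy}

From now on groups are finite unless we say otherwise, $K\geq 2$, and
\[ D:=\log K.\]
The letter $C$ denotes a constant which may change from line to line.

\begin{proposition}[Approximate groups]\label{basics}
Let $A\subseteq G$ be a $K$-approximate group, let $H\leq G$, and let $n\geq1$.
\begin{enumerate}
\item $A^n$ is a $K^n$-approximate group and is covered by $K^{n-1}$ left translates of $A$. Homomorphic images of $A$ are $K$-approximate groups.
\item $|A^n\cap xH|\leq K^{n-1}|A^2\cap H|$ for all $x$. If $n\geq2$ then $A^n\cap H$ is a $K^{2n-1}$-approximate group.
\item If $A^n$ meets exactly $r$ left cosets of $H$, then $|A|\leq r|A^2\cap H|\leq K^{n+1}|A|$.
\end{enumerate}
Now let $B\subseteq G$ be any nonempty set. The following hold with $C$ absolute.
\begin{enumerate}\setcounter{enumi}{3}
\item If $|B\cdot B|\leq K|B|$, then $B$ is covered by $K^C$ left translates of a $K^C$-approximate group of size at most $K^C|B|$.
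\item If $b_1b_2=b_3b_4$ has at least $|B|^3/K$ solutions in $B$, then some left translate of a $K^C$-approximate group of size at most $K^C|B|$ contains at least $K^{-C}|B|$ elements of $B$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) is immediate. If $z\in yA\cap xH$ then $yA\cap xH\subseteq z(A^2\cap H)$, which gives (ii) and the lower bound in (iii). For the upper bound, $A^{n+2}$ contains $r$ disjoint translates of $A^2\cap H$. Parts (iv) and (v) are \cite[Theorems 4.6 and 5.4]{tao-product}.
\end{proof}

We write $\HH$ for Shannon entropy and $\II$ for mutual information. The \emph{deficiency} of a random variable $X$ in a set of size $n$ is $\log n-\HH(X)$. In an abelian group the Ruzsa distance is $d[X;Y]:=\HH(X'-Y')-\frac12\HH(X)-\frac12\HH(Y)$, where $X',Y'$ are independent copies of $X,Y$. Let $U_W$ denote a uniform random element of $W$.

\begin{proposition}[Entropy in vector spaces]\label{entropy}
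For random variables in a finite vector space over $\FF_p$ we have the following.
\begin{enumerate}
\item $|\HH(X)-\HH(Y)|\leq 2d[X;Y]$. If $Z$ is independent of $X$ and of $Y$, then $\HH(Z+X)\leq\HH(Z+Y)+2d[X;Y]$.
\item For any $X,Y$ there is a subspace $W$ with $d[X;U_W]=O(p^3d[X;Y])$.
\item If $Z_1+Z_2+Z_3=0$, then
\[ \sum_z\PP(Z_3=z)\,d[(Z_1|Z_3=z);(Z_2|Z_3=z)]\leq\sum_{a<b}\II(Z_a;Z_b).\]
\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) follows from the entropic Ruzsa triangle inequality; see \cite[Appendix A]{ggmt1}. Part (ii) is \cite[Theorem 1.3]{ggmt2}. Part (iii) is the entropic Balog--Szemer\'edi--Gowers lemma \cite[Lemma A.2]{ggmt1}.
\end{proof}

\begin{lemma}[Sparse sets are rarely hit]\label{sparse}
Let $Z$ take values in a set partitioned into cells of size $n$, let $[Z]$ be the cell containing $Z$, and suppose $\HH(Z\mid[Z])\geq\log n-\Delta$. Then for any set $S$ and any $t>0$, the probability that $Z\in S$ and $|S\cap[Z]|<e^{-t}n$ is at most $(\Delta+1)/t$.
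\end{lemma}

\begin{proof}
If this probability is $q$, then conditioning on whether the event occurs gives $\HH(Z\mid[Z])\leq\log2+\log n-qt$.
\end{proof}

For a nonempty set $B\subseteq G$ put
\[ \phi_B(g):=|B\cap gB|/|B|.\]
Note that $\phi_B(g^{-1})=\phi_B(g)$. For a function or measure $\nu$ write $\tilde\nu(g):=\nu(g^{-1})$.

\begin{lemma}[Overlaps]\label{overlap}
\textup{(i)} If $\phi_B\geq\alpha$ on the support of a probability measure $\nu$, then the mean of $\phi_B$ with respect to $(\tilde\nu*\nu)^{*k}$ is at least $\alpha^{2k}$.

\textup{(ii)} If the mean of $\phi_B$ on a set $Y$ is at least $\alpha$, then $|B\cap Yb|\geq\alpha|Y|$ for some $b$.
\end{lemma}

\begin{proof}
Let $f=1_B/|B|^{1/2}$ and let $P$ be left convolution by $\nu$. The mean in (i) is $\langle(P^*P)^kf,f\rangle\geq\|Pf\|_2^{2k}\geq\langle Pf,f\rangle^{2k}$. For (ii), use $\sum_{g\in Y}|B\cap gB|=\sum_{b\in B}|B\cap Yb|$.
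\end{proof}

Call a random variable \emph{$K$-dense in $A$} if it takes values in $A$, each with probability at most $K/|A|$. The next lemma adapts the argument of Sanders \cite{sanders}. We ask only for overlaps of size $K^{-2\gamma}$, and in return the bounds are polynomial.

\begin{lemma}[Nearly invariant sets]\label{sanders}
Let $R\geq2$ and $\gamma>0$, and let $K$ be large in terms of these. Let $A\subseteq G$ be a $K$-approximate group and let $U\leq G$ satisfy $|UA^2|\leq K^R|A|$. Suppose that there is $V_0\subseteq A^2$ with $|V_0|\geq K^{-R}|A|$ and $[U:U\cap gUg^{-1}]\leq K^\gamma$ for all $g\in V_0V_0^{-1}$. Let $X,X'$ be independent and $K$-dense in $A$, and let $S=US$ satisfy $\PP(XX'\in S)\geq\frac1{32}$.

Then there are a nonempty set $B=UB\subseteq S\cap UA^2$ and a set $V\subseteq A^2$ with $|V|\geq K^{-C(R,\gamma)}|A|$, such that $\phi_B\geq K^{-2\gamma}$ on $V$.
\end{lemma}

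\begin{proof}
Set $\theta_0=\frac1{64}$, $\theta_{j+1}=\theta_j^2/2$, $c_0=2$ and $c_{j+1}=2c_j+2R+6$. Write
\[ N_j(B):=\{x\in A:\PP(xX'\in B)\geq\theta_j\},\]
and let $s_j$ be the least size of a set $B=UB\subseteq S\cap UA^2$ with $|N_j(B)|\geq K^{-c_j}|A|$. The set $S\cap UA^2$ qualifies, so $s_j\leq K^R|A|$. Also $s_j\geq\theta_j|A|/K$, which exceeds $K^{-2}|A|$ for the boundedly many $j$ we consider. Hence $s_{j+1}\geq K^{-\gamma}s_j$ for some $j\leq(R+2)/\gamma$. Let $B$ attain $s_j$.

Averaging over $y\in A^3$, we find a set $N=N_j(B)\cap V_0y$ of size at least $K^{-c_j-R-2}|A|$. By Cauchy--Schwarz, at least $\theta_{j+1}|N|^2$ pairs $(x,x')\in N\times N$ satisfy $\PP(xX'\in B,\ x'X'\in B)\geq\theta_{j+1}$. For such a pair, $g=xx'^{-1}$ lies in $A^2\cap V_0V_0^{-1}$, and $x\in N_{j+1}(B\cap gB)$. Let $V$ consist of those $g$ which arise from at least $\theta_{j+1}|N|^2/(2|A^2|)\geq K^{-c_{j+1}}|A|$ pairs. Then $|V|\geq\theta_{j+1}|N|/2$.

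If $g\in V$ then $|U(B\cap gB)|\geq s_{j+1}\geq K^{-\gamma}|B|$. Since $B\cap gB$ is invariant on the left under $U\cap gUg^{-1}$, it follows that $|B\cap gB|\geq K^{-2\gamma}|B|$.
\end{proof}

Lastly we need a standard consequence of hypercontractivity on product spaces, for which see \cite[Chapter 10]{odonnell}.

\begin{lemma}[Small-set expansion]\label{sse}
Let $T$ be a finite group. Let $\sigma$ be the law on $T^n$ under which the coordinates are independent, each being set to $1$ with probability $\frac34$ and otherwise chosen uniformly. There is $c=c(T)>0$ such that $\sum_{x\in B}\sigma*1_B(x)\leq\beta^c|B|$ for every $B\subseteq T^n$ of density at most $\beta$.
\end{lemma}

\section{Reduction to an inductive statement}

Theorem \ref{main} itself does not seem to pass from a quotient to an extension, so we induct on a more precise assertion.

\begin{definition}[Good classes]\label{good}
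Let $\CC$ be a class of finite groups, closed under isomorphisms and subgroups, whose members have bounded exponent and composition factors of bounded order. We call $\CC$ \emph{good} if there is an integer $k$ such that, for every $\eps>0$, the following holds for some $C=C(\CC,\eps)$ and all $K\geq C$.

Let $A$ be a $K$-approximate subgroup of $G\in\CC$, let $X_1,\dots,X_k$ be independent and $K$-dense in $A$, and suppose $\PP(X_1\cdots X_k\in S)\geq\frac12$. Then there are a $K^\eps$-approximate group $H\subseteq G$ and $x,y\in G$ with
\[ |H|\geq K^{-C}|A|\qquad\text{and}\qquad|S\cap xHy|\geq K^{-\eps}|H|.\]
\end{definition}

It is essential that $k$ does not depend on $\eps$. Note that $k$ may always be increased, by fixing the values of the extra variables.

\begin{mainagain}
\textup{(i)} Let $\CC$ be good and let $p$ be prime. Then the finite groups $G$ having a normal elementary abelian $p$-subgroup $M$ with $G/M\in\CC$ form a good class.

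\textup{(ii)} Let $\cS$ be a finite set of finite groups. Then the class $\CC(\cS)$ of groups which embed in a finite direct product of members of $\cS$ is good.
\end{mainagain}

\begin{lemma}[Iteration]\label{iterate}
Let $\CC$ be good. There is $C_0$ such that, for all $K\geq2$, every $K$-approximate subgroup $A$ of a group in $\CC$ is covered by $K^{C_0}$ left cosets of a subgroup of size at most $|A|$. Moreover, in Definition \ref{good} one may take $H$ to be a subgroup and $y=1$.
\end{lemma}

\begin{proof}
Let $b$ bound the orders of the composition factors. Descending a composition series, we see that
\begin{equation}\label{shrink}
\text{any $L\in\CC$ with $|L|\geq n\geq 1$ has a subgroup of size in $(n/b,n]$.}
\end{equation}
For $K$ below any fixed $K_0$ the first claim follows from this and Theorem \ref{qual}. So let $K$ be large, and assume inductively that the claim holds for $K^{1/2}$. Apply Definition \ref{good} with $\eps=\frac12$, the $X_i$ uniform on $A$, and $S=A^k$. The resulting $H$ has $K^{-C}|A|\leq|H|\leq K^k|A|$, and is covered by $K^{C_0/2}$ left cosets of a subgroup $L$ with $|L|\leq|H|$. Thus a left coset of $y^{-1}Ly$ contains at least $K^{-1-C-C_0/2}|A|$ elements of $A^k$. By Proposition \ref{basics} (ii) and (iii), $A$ is covered by $K^{k+2+C+C_0/2}$ left cosets of $y^{-1}Ly$. Applying \eqref{shrink} costs a further factor of at most $bK^k$. The total is at most $K^{C_0}$ if $C_0$ is large enough.

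For the last claim, use Definition \ref{good} with $\eps/(C_0+1)$, cover $H$ by cosets of a subgroup $L$, and note that $xLy$ is a left coset of $y^{-1}Ly$.
\end{proof}

\emph{Deduction of Theorem \ref{main}.} A group of type $(\ell,m,F)$ is locally finite and its subgroups have the same type, so we may assume that $G$ is finite. Factor $m$ into primes and refine the derived series of $G_0$ accordingly. This gives a characteristic series with elementary abelian factors, whose length and sequence of primes depend only on $\ell$ and $m$. By one application of Theorem \ref{main}$'$ (ii) and boundedly many of (i), $G$ lies in a good class depending only on $(\ell,m,F)$. Now apply Proposition \ref{basics} (iv), Lemma \ref{iterate} and \eqref{shrink}.\qed

\medskip
In proving Theorem \ref{main}$'$ we shall use the goodness of a quotient through the next lemma and its corollary. The proof is a form of sifting \cite{kelley-meka}.

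\begin{lemma}[Flattening]\label{flat}
Let $\CC$ be good, with $k$ as in Definition \ref{good}. Let $\eps>0$ and let $K$ be large in terms of $\CC,\eps$. Suppose that $A$ is a $K$-approximate subgroup of $G\in\CC$, and that $V\subseteq A$ has $|V|\geq|A|/K$. Then there are a subgroup $L$ with $|L|\geq K^{-C(\CC,\eps)}|A|$ and a probability measure $\nu$ on $V$, such that $\mu=(\tilde\nu*\nu)^{*k}$ is supported on $L$ and $\sum_g\mu(g)^2\leq K^\eps/|L|$.
\end{lemma}

\begin{proof}
Put $\delta_0=K^{-C_0-1}$. By Lemma \ref{iterate}, some coset $x_0L_0$ with $|L_0|\leq|A|$ contains at least $\delta_0|A|$ elements of $V$. Let $\eta>0$ be a constant to be chosen. Among the cosets $xL\subseteq x_0L_0$ choose one maximising $\delta[L_0:L]^{-\eta}$, where $\delta=|V\cap xL|/|L|$. Then $\delta\geq\delta_0$ and $[L_0:L]\leq\delta_0^{-1/\eta}$, so $L$ is large enough. Let $\nu$ be uniform on $V\cap xL$.

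For the rest of the proof, averages and convolutions are normalised over $L$. Let $f=\delta^{-1}1_{x^{-1}V\cap L}$ and $\psi=(\tilde f*f)^{*k}=|L|\mu$. By maximality, the mean of $f$ on a left coset of any $L'\leq L$ is at most $[L:L']^\eta$. The same holds for $\psi$, which is an average of left translates of $f$.

Suppose for a contradiction that $\EE\psi^2>K^\eps$, and let $S=\{\psi\geq K^\eps/10\}$. Since $\EE\psi=1$, at most a tenth of the mass of $\psi^2$ lies outside $S$. Write $\psi=f_1*\dots*f_{2k}$, so that $\psi(g)$ is the mean of $\prod_jf_j(y_{j-1}^{-1}y_j)$ over sequences with $y_0=1$, $y_{2k}=g$. Writing a second such sequence as $(y_jt_j)$ gives
\[ \psi^2=\EE_t\,f_1^t*\dots*f_{2k}^t,\qquad f_j^t(g):=f_j(g)f_j(t_{j-1}^{-1}gt_j),\]
where $t_0=t_{2k}=1$ and the other $t_j$ range over $L$. Each $\EE f_j^t$ is at most $\delta_0^{-1}$, so the $t$ for which some $\EE f_j^t$ is less than $\delta_0^{2k}/10$ contribute mass at most $\frac1{10}$. Hence, for one of the other $t$, at least half the mass of $f_1^t*\dots*f_{2k}^t$ lies in $S$.

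For this $t$ the densities $f_j^t/\EE f_j^t$ are at most $10\delta_0^{-2k-2}\leq K^{C_1}$, where $C_1=C_1(\CC)$. Apply Definition \ref{good}, as strengthened by Lemma \ref{iterate}, with $L$ as both the group and the approximate group, and with parameters $K^{C_1}$ and $\eps/(2C_1)$. We get a left coset of a subgroup of index at most $K^{C_2}$ in $L$ on which $S$ has density at least $K^{-\eps/2}$. Therefore $K^{\eps/2}/10\leq K^{C_2\eta}$. As $C_2$ does not depend on $\eta$, the choice $\eta=\eps/(4C_2)$ gives a contradiction.
\end{proof}

\begin{corollary}[Lifting]\label{lift}
Let $\CC$ and $k$ be as above, let $R\geq1$ and $\eps>0$, and let $K$ be large in terms of these. Let $\pi:G\to Q$ be a surjective homomorphism with $Q\in\CC$, and let $A\subseteq G$ be a $K^R$-approximate group. Let $B$ be a subset of a group containing $G$, and suppose that $\phi_B\geq\alpha$ at $K^{-R}|A|$ or more points of $A$. Then there is $L\leq Q$ with $|L|\geq K^{-C(\CC,R,\eps)}|\pi(A)|$ such that at least $\frac14\alpha^{4k}K^{-\eps}|L|$ elements of $L$ have a preimage $g$ with $\phi_B(g)\geq\frac12\alpha^{2k}$.
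\end{corollary}

\begin{proof}
Let $V=\{g\in A:\phi_B(g)\geq\alpha\}$. Proposition \ref{basics} gives $|\pi(V)|\geq K^{-3R}|\pi(A)|$. Apply Lemma \ref{flat} to $\pi(V)$, with parameters $K^{3R}$ and $\eps/(3R)$, and lift the measure obtained to a probability measure $\nu$ on $V$. By Lemma \ref{overlap} (i), the set where $\phi_B\geq\frac12\alpha^{2k}$ has $(\tilde\nu*\nu)^{*k}$-measure at least $\frac12\alpha^{2k}$. So its image has $\mu$-measure at least $\frac12\alpha^{2k}$, and Cauchy--Schwarz completes the proof.
\end{proof}

\section{Sums in a vector space}

This section supplies the abelian input. It says that a sum of $p$ dense random variables is nearly uniform along a large subspace.

\begin{proposition}\label{abelian}
Let $E$ be a finite vector space over $\FF_p$ and let $\eps>0$. Let $(X_j,\Omega_j)$, $1\leq j\leq p$, be independent pairs of random variables with $X_j\in E$ and $\HH(X_j\mid\Omega_j)\geq\log|E|-\Delta$. Then there is a subspace $W$ with $\log[E:W]\leq C(p,\eps)\Delta$ and
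\[ \HH\big(X_1+\dots+X_p\;\big|\;(\Omega_j,X_j+W)_{j\leq p}\big)\geq\log|W|-\eps\Delta.\]
\end{proposition}

The array and the three linear forms in Step 3 below come from \cite{ggmt2}. The passage to children in Step 2 resembles channel polarisation \cite{arikan}.

\begin{proof}
By a \emph{source} we mean a random vector $X$ together with some side information $\Omega$. Entropies involving sources are always conditional on their side information. Let $\Delta(X)$ be the deficiency of $X$ in its ambient space, and let $X^{(n)}$ be the sum of $n$ independent copies of $X$, with all their side information. Then $\Delta(X^{(n)})$ is nonincreasing in $n$. Call $X$ \emph{symmetric} if the conditional law of $X$ given $\Omega$, viewed as a random measure, has the same distribution as each of its nonzero dilates.

A source is \emph{$n$-derived} from $X$ if it is a linear form $l$ in $n$ independent copies of $X$, where the side information consists of that of the copies and the values of some further linear forms, whose span does not contain $l$. Sources derived from symmetric ones are symmetric.

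Given $W$, fix a linear projection $P:E\to W$, and let $X_W$ be the source $PX$ in $W$ with side information $(\Omega,X+W)$. Then $\Delta(X_W)\leq\Delta(X)$, and $X_W$ is symmetric if $X$ is. We shall prove that for every symmetric $X$ there is $W$ with
\begin{equation}\label{symm}
\log[E:W]\leq C(p,\eps)\Delta(X),\qquad\Delta(X_W^{(p)})\leq\eps\Delta(X_W).
\end{equation}
This suffices. Indeed take $X=\lambda X_J$ with side information $(\lambda,J,\Omega_J)$, where $\lambda\in\FF_p^\times$ and $J\in\{1,\dots,p\}$ are uniform and independent. Then $\Delta(X_W^{(p)})$ is an average of nonnegative terms, in which the deficiency we want to bound has weight at least $p^{-2p}$.

Let $\eta,\gamma>0$ be small in terms of $p$ and $\eps$, and put $N=p^{\lceil1/\gamma\rceil}$.

\step{Step 1: the choice of $W$.} Let $U$ be uniform in $E$, take independent copies $X_{\lambda,i}$ of $X$ for $\lambda\in\FF_p$ and $i\leq N$, and let $O$ be the list of all $(\lambda U+X_{\lambda,i},\Omega_{\lambda,i})$. Then $\II(U;O)\leq pN\Delta(X)$. Choose $W$ maximising $\II(U+W;O)-\eta\log[E:W]$. Comparison with $W=E$ gives $\log[E:W]\leq pN\Delta(X)/\eta$. We claim that if $T$ is $n$-derived from $X_W$ with $n\leq N$, then
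\begin{equation}\label{spread}
\log[W:W']-\HH(T+W')\leq\eta\log[W:W']\qquad\text{for all }W'\leq W.
\end{equation}
To see this, choose $a\in\FF_p^n$ on which $l$ equals $1$ and the further forms vanish, and build $T$ from the copies $X_{a_i,i}$. From $O$ and $U+W$ one can compute both $PU+T$ and the side information of $T$. So the left side of \eqref{spread} is at most
\[ \II(U+W';O\mid U+W)=\II(U+W';O)-\II(U+W;O),\]
and the claim follows from maximality.

\step{Step 2: an extremal source.} For a source $T$ put $\rho(T)=\Delta(T^{(p)})/\Delta(T)\in[0,1]$, with $0/0=0$. Fix a basis $l_1,\dots,l_p$ of the linear forms in $p$ variables, with $l_1$ the sum. The $j$th \emph{child} $Y_j$ of $T$ is the form $l_j$ in $p$ independent copies of $T$, with $l_1,\dots,l_{j-1}$ added to the side information. By the chain rule $\sum_j\Delta(Y_j)=p\Delta(T)$, and the children of an $n$-derived source are $pn$-derived.

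Suppose that \eqref{symm} fails, so that $\rho(X_W)>\eps$. Starting from $X_W$, pass to a child whenever this increases $\rho$ by more than $\gamma$. After at most $1/\gamma$ steps we reach a source $T$ obeying \eqref{spread}, with $\rho:=\rho(T)>\eps$ and $\rho(Y_j)\leq\rho+\gamma$ for all its children.

Take independent copies $T_{ij}$ of $T$, for $i,j\in\FF_p$. Let $\mathbf r$ and $\mathbf c$ be the vectors of row sums and of column sums, let $\Sigma$ be the total sum, and put $I=\II(\mathbf r;\mathbf c\mid\Sigma)$. Each row provides a copy of $Y_j$, and these copies add up to $l_j(\mathbf c)$. If $j\geq2$, their side information determines $\mathbf r$ and $l_1(\mathbf c),\dots,l_{j-1}(\mathbf c)$. Hence
\[ \sum_j\Delta(Y_j^{(p)})\geq p\log|W|-\HH(\Sigma)-\HH(\mathbf c\mid\mathbf r)=p\log|W|-\HH(\mathbf c)+I=p\rho\Delta(T)+I.\]
Since $\Delta(Y_j^{(p)})\leq(\rho+\gamma)\Delta(Y_j)$ and $\Delta(Y_1)=\rho\Delta(T)$, we conclude that
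\begin{equation}\label{tight}
I\leq p\gamma\Delta(T),\qquad\Delta(T^{(p^2)})=\Delta(Y_1^{(p)})\geq(\rho^2-p\gamma)\Delta(T).
\end{equation}

\step{Step 3: the contradiction.} Put $Z_1=\sum iT_{ij}$, $Z_2=\sum jT_{ij}$ and $Z_3=-Z_1-Z_2$. Any two of $i$, $j$, $-i-j$ are coordinates on $\FF_p^2$, so by relabelling the array we get $\II(Z_a;Z_b\mid\Sigma)\leq I$ for $a\neq b$. Let $\xi$ consist of $Z_3$, $\Sigma$ and the side information of the array. By Proposition \ref{entropy} (iii) and (ii) there are subspaces $W_\xi\leq W$ such that $d_\xi:=d[(Z_1|\xi);U_{W_\xi}]$ has mean $O_p(I)$.

Let $T'$ be one more independent copy of $T$. For each fixed $\xi$, Proposition \ref{entropy} (i) and \eqref{spread} give
\[ \log|W|-\HH(T'+Z_1\mid\xi)\leq\eta\log[W:W_\xi]+2d_\xi\leq\eta\big(\log|W|-\HH(Z_1\mid\xi)\big)+4d_\xi.\]
Average over $\xi$. The forms $\Sigma,Z_3,Z_1$ are linearly independent, so by the chain rule the bracket has mean at most $p^2\Delta(T)$. By symmetry of $T$, the left side has mean at least $\Delta(T^{(p^2-p+1)})\geq\Delta(T^{(p^2)})$. With \eqref{tight} this yields $\eps^2\leq p^2\eta+O_p(\gamma)$, which is false for small $\eta$ and $\gamma$.
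\end{proof}

\section{Abelian extensions}

We now prove Theorem \ref{main}$'$ (i), with $k=p+2$. Let $M\lhd G$ be an elementary abelian $p$-group with $G/M\in\CC$, let $\pi$ be the quotient map, and let $A$, $X_1,\dots,X_{p+2}$ and $S$ be as in Definition \ref{good}. Implied constants may depend on $p$ and $\CC$. It is enough to obtain the conclusion with $O(\eps)$ in place of $\eps$, and we may take $\eps<1$ and $K$ large in terms of all the other parameters.

Here is the plan. Lemma \ref{sanders} gives a set $B$ for which the level sets of $\phi_B$ form a long chain, each nearly multiplying into the next. We want two consecutive ones of almost the same size. The difficulty is that the longer the chain, the smaller its first member. We therefore restrict to a subgroup $L$ of $G/M$, and make $B$ invariant under a subgroup $U\leq M$ which stays large however long the chain is. Every level set then has size comparable to $|L||U|$.

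For $U,U'\leq M$ write $U^g=g^{-1}Ug$ and $\delta(U,U')=\log[U+U':U\cap U']$. This is a conjugation-invariant metric. For $R\geq1$, call $U$ \emph{$R$-close} if $|U|\leq K^R|A^2\cap M|$ and $|A^2\cap U|\geq K^{-R}|A^2\cap M|$.

\begin{lemma}\label{close}
Let $U$ be $R$-close.
\begin{enumerate}
\item If $U'$ is $R$-close then $\delta(U,U')=O(RD)$. If $\delta(U,U')\leq RD$ then $U'$ is $O(R)$-close.
\item If $x\in A^n$ then $U^x$ is $O(R+n)$-close. Also $|UA^n|\leq K^{O(R+n)}|A|$, and each set $A^n\cap gM$ meets at most $K^{O(R+n)}$ left cosets of $U$.
\item Each coset of $M$ contains at most $K^{O(R)}|U|$ elements of $UA^4U$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Proposition \ref{basics} (ii) and (iii) throughout. For (i), note that $|A^2\cap U||A^2\cap U'|\leq|U\cap U'||A^4\cap M|$; in the other direction, some coset of $U\cap U'$ contains a proportion at least $K^{-R}$ of $A^2\cap U$. For (ii), note that $(A^2\cap U)^x\subseteq A^{2n+2}\cap U^x$, and that the cosets in question give disjoint translates of $A^2\cap U$ in $A^{n+2}\cap gM$. For (iii) we may take the coset to be $gM$ with $g\in A^4$. The set in question is then $(A^4\cap gM)U^gU$, and (i) and (ii) apply.
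\end{proof}

\step{Step 1: invariance under a subspace.} By Theorem \ref{ggmt}, applied to $A^2\cap M$, there is an $O(1)$-close subspace $E\leq M$. The cosets of $M$ which $X_j$ hits with probability less than $1/(K|\pi(A)|)$ have total probability at most $1/K$. So we may condition each of $X_1,\dots,X_{p-1}$ to lie in one of the other cosets $Mx_j$, where $x_j\in A$, in such a way that $Z:=X_1\cdots X_{p+2}$ lies in $S$ with probability at least $\frac14$. Then $\HH(X_j)\geq\log|A^2\cap M|-4D$ for $j<p$.

Moving the $x_j$ to the right, write $Z=B_1\cdots B_p$. Here, for $j<p$, $B_j\in A^{2p}\cap M$ is a fixed conjugate of $X_jx_j^{-1}$, while $B_p=x_1\cdots x_{p-1}X_pX_{p+1}X_{p+2}$ lies in $A^{p+2}$ and has entropy at least $\log|A|-D$. The $B_j$ are independent. Let $\Omega_j$ be the coset $EB_j$, and write $B_j=e_jr_j$, where $e_j\in E$ and $r_j$ is a representative depending only on $\Omega_j$. Lemma \ref{close} (ii) gives $\HH(e_j\mid\Omega_j)\geq\log|E|-O(D)$. Since $M$ is abelian, $Z=e_1\cdots e_pr_1\cdots r_p$. Proposition \ref{abelian} therefore provides $W\leq E$, of index $K^{O_\eps(1)}$, with
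\[ \HH(Z\mid WZ)\geq\log|W|-\eps D/16.\]

Let $S_1$ be the union of the right cosets of $W$ in which $S$ has density at least $K^{-\eps}$. By Lemma \ref{sparse}, $\PP(Z\in S_1)\geq\frac18$. Fix a value $z$ of $X_1\cdots X_{p-1}$ for which this persists, and replace $S,S_1,W$ by $z^{-1}S,z^{-1}S_1,W^z$. Writing $Y=X_{p+1}X_{p+2}$, we now have $\PP(X_pY\in S_1)\geq\frac18$. Hence
\[ A_0:=\{x\in A:\PP(xY\in S_1)\geq\tfrac1{16}\}\]
has size at least $K^{-2}|A|$. By Lemma \ref{close} there is $R=R(\eps)\geq1$ such that
\begin{equation}\label{Wclose}
W\text{ is $R$-close},\qquad\delta(W,W^x)\leq RD,\qquad|W^xA^2|\leq K^R|A|\qquad(x\in A).
\end{equation}

\step{Step 2: an almost normal subspace.} This step is an approximate analogue of the theorem of Schlichting \cite{schlichting} and Bergman and Lenstra \cite{bergman-lenstra} on uniformly commensurable subgroups. Set
\[ n=\lceil64(3R+4)/\eps\rceil,\qquad\lambda=\frac1{12n^2(R+1)}.\]
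Let $\gamma\in(0,1)$ be a constant to be chosen in Step 4, and let $\gamma'\leq1/(2n)$ be small in terms of $R$, $\lambda$ and $\gamma$. For $U\leq M$ and $x\in A_0$ define
\[ y(U,x)=\log[U:U\cap W^x],\qquad s(U)=\log\frac{|W|}{|U|},\qquad\Psi(U,x)=y(U,x)+\lambda\kappa(s(U)),\]
where $\kappa(s)=2s-\sqrt{s^2+D^2}$. The function $\kappa$ is strictly concave, with $1<\kappa'<3$. Since $s\geq-y$, we have $\Psi\geq\frac12y+\lambda\max(s,0)-D$. In particular,
\begin{equation}\label{apriori}
\Psi(U,x)\leq RD\quad\Longrightarrow\quad y(U,x)\leq2(R+1)D\ \text{ and }\ |s(U)|\leq(R+1)D/\lambda.
\end{equation}

Let $c_0=2$ and $c_{j+1}=2c_j+2$. Let $m_j$ be the least number such that, for some $U\leq M$, at least $K^{-c_j}|A|$ elements $x\in A_0$ have $\Psi(U,x)\leq m_j$. Taking $U=W$ shows that $RD\geq m_0\geq m_1\geq\dots\geq-D$. Choose $j\leq(R+1)/\gamma'$ with $m_{j+1}\geq m_j-\gamma'D$. Let $U$ attain $m_j$, and put $A_1=\{x\in A_0:\Psi(U,x)\leq m_j\}$. By the definition of $m_{j+1}$,
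\begin{equation}\label{minimal}
\#\{x\in A_0:\Psi(U',x)<m_j-\gamma'D\}<K^{-c_{j+1}}|A|\qquad\text{for every }U'\leq M.
\end{equation}
By \eqref{Wclose}, \eqref{apriori} and Lemma \ref{close}, the subspace $U$ is $R'$-close, where \emph{$R'$ depends on $\eps$ but not on $\gamma$ or $\gamma'$}.

Let $V_0\subseteq A^2$ be the set of $g$ with $|A_1\cap A_1g|\geq|A_1|^2/(2|A^2|)$. Then $|V_0|\geq|A_1|/2$. We claim that
\begin{equation}\label{normal}
\delta(U,U^g)\leq\gamma D/2\qquad\text{for }g\in V_0.
\end{equation}
For such $g$ we have $|A_1\cap A_1g|\geq2K^{-c_{j+1}}|A|$. So by \eqref{minimal} there is $x\in A_1\cap A_1g$ with both $\Psi(U\cap U^g,x)$ and $\Psi(U+U^g,x)$ at least $m_j-\gamma'D$. On the other hand $\Psi(U,x)\leq m_j$ and $\Psi(U^g,x)=\Psi(U,xg^{-1})\leq m_j$. Since $y(U,x)=\log[U+W^x:W^x]$, we have
\[ y(U\cap U^g,x)+y(U+U^g,x)\leq y(U,x)+y(U^g,x).\]
With $s=s(U)$ and $t=\frac12\delta(U,U^g)$, it follows that
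\[ 2\kappa(s)-\kappa(s+t)-\kappa(s-t)\leq2\gamma'D/\lambda.\]
By the bound on $|s|$ in \eqref{apriori}, the left side is at least $c\min(t,D)^2/D$ for some $c=c(R,\lambda)>0$. This gives \eqref{normal} if $\gamma'$ is small enough.

\step{Step 3: invariance under $U$.} The subspace $U$ need not be nearly contained in any $W^x$, so we must check that a translate of $S_1$ is still dense in many cosets of $U$. By \eqref{Wclose} and \eqref{apriori} we have $|UA^2|\leq K^{3R+2}|A|$. Since $\HH(Y)\geq\log|A|-D$, this gives
\begin{equation}\label{defU}
\HH(Y\mid UY)\geq\log|U|-(3R+3)D.
\end{equation}
Put $U_0=U$. For $i=1,\dots,n$, use \eqref{minimal} to choose $a_i\in A_1$ with $\Psi(U_{i-1},a_i)\geq m_j-\gamma'D$, and put $U_i=U_{i-1}\cap W^{a_i}$. Then $\log[U:U_i]\leq2n(R+1)D$ by \eqref{apriori}. Comparing $\Psi(U,a_i)$ with $\Psi(U_{i-1},a_i)$, we find
\[ y(U,a_i)-y(U_{i-1},a_i)\leq\gamma'D+3\lambda\log[U:U_{i-1}]\leq D/n.\]
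Summing gives $\sum_iy(U,a_i)\leq\log[U:U_n]+D$. The cosets $(U\cap W^{a_i})Y$ together determine $U_nY$, and so by \eqref{defU}
\[ \sum_{i=1}^n\Big(y(U,a_i)-\HH\big((U\cap W^{a_i})Y\mid UY\big)\Big)\leq\log[U:U_n]+D-\HH(U_nY\mid UY)\leq(3R+4)D.\]
Choose $a=a_i$ for which the summand is at most $\eps D/64$.

The set $a^{-1}S_1$ is a union of right cosets of $U\cap W^a$, and it contains $Y$ with probability at least $\frac1{16}$. Let $S_2$ be the union of the right cosets of $U$ in which it has density at least $K^{-\eps}$. Lemma \ref{sparse}, applied to the variable $(U\cap W^a)Y$, shows that $\PP(Y\in S_2)\geq\frac1{32}$.

\step{Step 4: the approximate group.} In view of \eqref{normal} we may apply Lemma \ref{sanders} to $U$, $S_2$, $X_{p+1}$ and $X_{p+2}$. We obtain $B=UB\subseteq S_2\cap UA^2$ such that $\phi_B\geq K^{-2\gamma}$ at $K^{-C(\eps,\gamma)}|A|$ or more points of $A^2$. Let $k'$ be the integer attached to $\CC$. Corollary \ref{lift}, applied to $A^2$ with its parameter $\eps$ equal to $1$, gives a subgroup $L\leq G/M$ with $|L|\geq K^{-C(\eps,\gamma)}|\pi(A)|$. Define
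\[ t_i=5\cdot3^ik'\gamma,\qquad\Sigma_i=\{g\in\pi^{-1}(L):\phi_B(g)\geq K^{-t_i}\}.\]
If $\gamma\leq1/(10k')$, the corollary tells us that $|\pi(\Sigma_0)|\geq K^{-2}|L|$. The sets $\Sigma_i$ are increasing, symmetric, invariant under multiplication by $U$, and contained in $BB^{-1}\subseteq UA^4U$. By Lemma \ref{close} (iii),
\[ K^{-2}|L||U|\leq|\Sigma_i|\leq K^{O(R')}|L||U|\qquad\text{for all }i\geq 0.\]
Hence $|\Sigma_{i+1}|\leq K^\eps|\Sigma_i|$ for some $i\leq i_0$, where $i_0=O(R'/\eps)$. As $i_0$ does not depend on $\gamma$, we may choose $\gamma$ so that also $t_{i_0+1}\leq\eps$.

By Lemma \ref{overlap} (i), the mean of $\phi_B(gh)$ over $g,h\in\Sigma_i$ is at least $K^{-2t_i}$. So a proportion at least $K^{-2t_i}-K^{-3t_i}\geq K^{-\eps}$ of these products lie in $\Sigma_{i+1}$. By Cauchy--Schwarz the equation $g_1g_2=g_3g_4$ has at least $K^{-3\eps}|\Sigma_i|^3$ solutions in $\Sigma_i$. Proposition \ref{basics} (v) now gives a $K^{O(\eps)}$-approximate group $H$, a left translate of which has a proportion at least $K^{-O(\eps)}$ of its elements in $\Sigma_i$. Moreover
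\[ |H|\geq K^{-O(\eps)}|\Sigma_i|\geq K^{-C(\eps)}|\pi(A)||A^2\cap M|\geq K^{-C(\eps)}|A|.\]

By Lemma \ref{overlap} (ii), some two-sided translate $H'$ of $H$ satisfies $|H'\cap S_2|\geq K^{-O(\eps)}|H|$. Averaging over $u\in U$ and using the definition of $S_2$, we find $u$ with $|auH'\cap S_1|\geq K^{-\eps}|H'\cap S_2|$. In the same way there is $w\in W$ with $|wauH'\cap S|\geq K^{-2\eps}|H'\cap S_2|$. This proves Theorem \ref{main}$'$ (i).\qed

\medskip
The class of trivial groups is good, so Theorem \ref{main} is now established for solvable groups.

\section{Powers of a finite group}

We turn to Theorem \ref{main}$'$ (ii). We may regard $\cS$ as a set of isomorphism types closed under subgroups and quotients, and we induct on $|\cS|$. Let $F\neq1$ have maximal order in $\cS$ and put $\cS'=\cS\setminus\{F\}$, so that $\CC(\cS')$ is good. If $F$ has two minimal normal subgroups, then it embeds in a product of two proper quotients, and $\CC(\cS)=\CC(\cS')$. Otherwise let $T$ be its unique minimal normal subgroup. Every $G\in\CC(\cS)$ embeds in some $\Gamma\times F^I$ with $\Gamma\in\CC(\cS')$, and $G/(G\cap T^I)\in\CC(\cS')$. If $T$ is abelian we are done by part (i). So assume that $T$ is a product of nonabelian simple groups, permuted transitively by $F$. Implied constants may now depend on $\cS$.

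We use a familiar observation from the theory of varieties of groups \cite[Chapter 5]{neumann}.
\begin{quote}
$(*)$ If finitely many normal subgroups of a group $\Phi$ all have nontrivial image under a surjection $\Phi\to F$, then the image of their intersection contains $T$.
\end{quote}
Indeed each image contains $T=[T,T]$, and the intersection contains the iterated commutator. Apply this with $\Phi$ free of finite rank, and with the kernels of all homomorphisms from $\Phi$ to members of $\cS'$. Since $F$ is not a section of any member of $\cS'$, we get a word $w$ which is a law in $\CC(\cS')$ but not in $F$.

The main task is to show that $A$ may be taken to be dense in the nonabelian part.

\begin{lemma}\label{dense}
Let $A$ be a $K$-approximate subgroup of $G\in\CC(\cS)$, and let $V\subseteq A$ have $|V|\geq|A|/K$. Then there is a subgroup $G_1\leq G$, some left coset of which contains at least $K^{-O(1)}|A|$ elements of $V$, with the following property. It can be identified with a subgroup of some $\Gamma\times F^I$, where $\Gamma\in\CC(\cS')$, in such a way that it contains $N=T^I$ and $|A^2\cap N|\geq K^{-O(1)}|N|$.
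\end{lemma}

\begin{proof}
Fix an embedding $G\leq\Gamma_0\times F^{I_0}$ with $\Gamma_0\in\CC(\cS')$. Subscripts will denote projections to sets of coordinates. We use constants $\eps_1$, $s_0\geq1$ and $\eta$, which are chosen in that order in Step 5.

\step{Step 1: a minimiser.} The use of a penalised minimiser and a fibring inequality follows \cite{gmt,ggmt1,raghavan}. Choose independent $V$-valued variables $X_1,X_2,X_3$ minimising
\[ \HH(X_1X_2X_3)-(\tfrac13+\eta)\sum_j\HH(X_j).\]
For a homomorphism $\pi$ on $G$ put $d_\pi=\HH(\pi(X_1X_2X_3))-\frac13\sum_j\HH(\pi X_j)\geq0$. Comparison with the uniform distribution on $V$ gives
\begin{equation}\label{global}
d_{\mathrm{id}}\leq3D,\qquad\HH(X_2)\geq\log|V|-3D/\eta.
\end{equation}
For any $L\leq G$ define random cosets by $v_4=L$ and $v_j=X_jv_{j+1}$. Given $v=(v_1,v_2,v_3)$ the $X_j$ remain independent. Also $\HH(X_j\mid v)=\HH(X_j)-\HH(v_j\mid v_{j+1})$ and $\HH(X_1X_2X_3\mid v)\leq\HH(X_1X_2X_3)-\HH(v_1)$. So minimality implies
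\begin{equation}\label{stable}
\HH(v_1)\leq(\tfrac13+\eta)\sum_j\HH(v_j\mid v_{j+1}).
\end{equation}
In particular, taking $L$ to be the kernel of the projection $\pi_R$ to $F^R$, where $R\subseteq I_0$,
\begin{equation}\label{local}
d_{\pi_R}\leq3\eta|R|\log|F|.
\end{equation}

\step{Step 2: small sets of coordinates.} Suppose $|R|\leq s_0$ and write $\pi=\pi_R$. If $d_\pi$ were zero, each $\pi X_j$ would be uniform on $g_{j-1}Lg_j^{-1}$, for some $L\leq F^R$ and some $g_0,\dots,g_3$ with $g_3=1$. This is because $\HH(YY')=\HH(Y')$, for independent $Y,Y'$, forces the law of $Y'$ to be left-invariant under $y_1^{-1}y_2$ for all values $y_1,y_2$ of $Y$. By \eqref{local} and compactness, the laws of the $\pi X_j$ are as close as we like to such a triple when $\eta$ is small.

Put $\alpha_j=\PP(\pi X_j\notin g_{j-1}Lg_j^{-1})$ and $\alpha=\sum\alpha_j$, and apply \eqref{stable} to $\pi^{-1}(L)$. The coset $v_1$ differs from its typical value if exactly one of the three exceptional events occurs, and not if none does. So $\HH(v_1)\geq\alpha\log\frac1\alpha-O_{s_0}(\alpha)$, whereas
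\[ \sum_j\HH(v_j\mid v_{j+1})\leq\sum_j\alpha_j\log\tfrac1{\alpha_j}+O_{s_0}(\alpha)\leq\alpha\log\tfrac1\alpha+O_{s_0}(\alpha).\]
As $\alpha$ is small, this forces $\alpha=0$.

Fix a value $x_0$ of $X_2$, put $X=x_0^{-1}X_2$, and let $G_1$ be generated by the values of $X$. By \eqref{global}, $x_0G_1$ contains enough of $V$. We have just shown that for $|R|\leq s_0$ the variable $X_R$ is as close as we like to uniform on $\pi_R(G_1)$.

Absorb into $\Gamma_0$ the coordinates in which $G_1$ does not surject onto $F$. Among the others, keep just one coordinate for each kernel in $G_1$. This identifies $G_1$ with a subgroup of some $\Gamma\times F^I$. For $i\in I$, apply $(*)$ to the $i$th projection, using the kernels of the other projections to $F$ and the kernel of $G_1\to\Gamma\times(F/T)^I$. The former are distinct from the $i$th kernel and have the same index, and the latter contains the values of $w$, so all have nontrivial image. Thus $G_1\supseteq T^I$. We may also assume that every coordinate of $X$ in $I$ takes each value in $F$ with probability at least $1/(2|F|)$.

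\step{Step 3: entropy of words.} Suppose that $Y_0,\dots,Y_{2r}$ each have the law of $X$, with \emph{any} joint distribution. We claim that
\begin{equation}\label{words}
\HH\big(\pi(Y_0Y_1^{-1}Y_2\cdots Y_{2r-1}^{-1}Y_{2r})\big)\leq\HH(\pi X)+(6r+3)d_\pi.
\end{equation}
We may replace $X$ by $X_2$, and we suppress $\pi$. Let $h=\HH(X_1X_2X_3)$, so that $h-3d_\pi\leq\HH(X_j)\leq h$. Take further independent variables $U_0,\dots,U_{2r+1}$, with the law of $X_1$ for even indices and of $X_3$ for odd ones. Put $P_i=U_iY_iU_{i+1}$ for even $i$ and $P_i=U_{i+1}Y_iU_i$ for odd $i$. Each $P_i$ has entropy $h$. Given $U_0$ and $U_{2r+1}$, the $P_i$ determine the word in \eqref{words}. Given the $Y_i$ as well, they determine $U_1,\dots,U_{2r}$. So the word has entropy at most $(2r+1)h-2r(h-3d_\pi)$, which proves the claim.

\step{Step 4: concentrating the deficiency.} For $J\subseteq I$ put
\[ \Delta_0(J)=|J|\log|T|-\HH(X_J\mid X_JT^J),\]
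which is increasing in $J$. Fix $R\subseteq I$, and let $\pi$ be either $\pi_R$ or, if $R=I$, the identity. In this step we write $X$ for $\pi X$ and $d$ for $d_\pi$, and we let $\bar X=XT^R$. For disjoint $J,P\subseteq R$ put
\[ \Delta(J\mid P)=|J|\log|T|-\HH(X_J\mid X_P,\bar X),\qquad\Delta(J)=\Delta(J\mid\emptyset).\]
These quantities are nonnegative, increase with $P$, and obey the chain rule. We claim that there is $J^*\subseteq R$ with
\begin{equation}\label{concentrate}
|J^*|\leq C_1\Delta(R),\qquad\Delta(R)\leq C_1(\Delta_0(J^*)+d),
\end{equation}
where $C_1\geq1$ depends only on $\cS$. We need three estimates.

First, order $R$ in any way, and let $\zeta_i=\Delta(\{i\}\mid\{j:j<i\})$. With $\theta=1/(8|T|)$ we have
\begin{equation}\label{thin}
\sum_{i:\,\zeta_i\leq\theta}\zeta_i=O(d).
\end{equation}
Indeed, a law on $T$ at $\ell^1$-distance $u$ from uniform has deficiency between $u^2/2$ and $|T|u^2$, and $u$ is submultiplicative under convolution. So a product of independent variables of deficiencies $a,b$ in cosets of $T$ has deficiency at most $\min(a,4|T|ab)$. Let $X',X''$ be independent copies of $X$, and expose the coordinates of all three variables in order, given their cosets of $T^R$. This gives
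\[ \HH(XX'^{-1}X'')\geq\HH(X)+\sum_i\big(\zeta_i-\min(\zeta_i,4|T|\zeta_i^2)\big),\]
and \eqref{thin} follows from \eqref{words}.

The other two estimates are that, for any $\kappa>0$ and any disjoint $J,P_1,P_2\subseteq R$,
\begin{align}
\Delta(J)&\leq\kappa|J|+O_\kappa(\Delta_0(J)+d),\label{top}\\
\Delta(J\mid P_1\cup P_2)&\leq\kappa|J|+O_\kappa(\Delta_0(J)+d)+O\big(\Delta(J\mid P_1)+\Delta(J\mid P_2)\big).\label{union}
\end{align}
Both come from one construction. Let $P$ be disjoint from $J$. Let $Z$ be a word of bounded length in variables $Y^{-1}Y'$, where $Y$ and $Y'$ have the law of $X$. Suppose that $Z\in T^R$ and $Z_P=1$ always, and that $\PP(Z_i\neq1)\geq c$ for all but $b$ indices $i\in J$, where $c>0$ is a constant. We show that
\begin{equation}\label{general}
\Delta(J\mid P)\leq b\log|T|+\kappa|J|+O_\kappa(\Delta_0(J)+d).
\end{equation}
Take independent copies $X^{[s]}$, $Z^{[s]}$ for $s\leq r$, independent also of $X$, and put $Z'=\prod_sX^{[s]}Z^{[s]}(X^{[s]})^{-1}$. By the chain rule,
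\[ \HH(Z'X)\geq\HH(X_P,\bar X)+\HH(Z'_J)+\HH(X\mid X_{P\cup J},\bar X).\]
Since \eqref{words} applies to $Z'X$, we get $\Delta(J\mid P)\leq|J|\log|T|-\HH(Z'_J)+O(rd)$.

To estimate $\HH(Z'_J)$, order $J$. For $i\in J$, condition on all the $Z^{[s]}$, on the cosets $X^{[s]}_JT^J$, and on the coordinates of the $X^{[s]}_J$ before $i$. This fixes the earlier coordinates of $Z'_J$. The $X_i^{[s]}$ remain independent, with mean deficiency $\zeta_i'$ in their cosets of $T$, where $\sum_i\zeta'_i=\Delta_0(J)$. If they were exactly uniform on these cosets, each factor of $Z'_i$ would be uniform on a conjugacy class of $T$. If $\PP(Z_i\neq 1)\geq c$, this class is nontrivial in any given simple factor of $T$ with probability at least $c/(2|F|)$, independently for different $s$. A product of many independent elements of nontrivial classes of a simple group is close to uniform. So the law of $Z'_i$ would be at mean $\ell^1$-distance at most $\tau_r$ from uniform, where $\tau_r\to0$ as $r\to\infty$. The true mean distance is at most $\tau_r+r\sqrt{2\zeta_i'}$. For suitable $r=r(\kappa)$ the mean deficiency of $Z_i'$ is therefore at most $\kappa+O_\kappa(\zeta'_i)$. Summing over $i$ proves \eqref{general}.

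For \eqref{top}, take $P=\emptyset$ and let $Z$ be the word $w$ in variables $Y^{-1}Y'$, with all the $Y,Y'$ independent. Then $b=0$. For \eqref{union}, take $Z=[Z^1,Z^2]$ with $Z^1,Z^2$ independent, where $Z^a=Y^{-1}Y'$ for two copies $Y,Y'$ of $X$ which share the value of $(X_{P_a},\bar X)$ and are conditionally independent given it. Then $Z$ is trivial on $P_1\cup P_2$. The deficiencies of the $Z_i^a$ in $T$, for $i\in J$, sum to at most $\Delta(J\mid P_a)$. When those of $Z_i^1$ and $Z_i^2$ are both below a small constant we have $\PP(Z_i\neq1)\geq c$, as $T$ is nonabelian. So $b=O(\Delta(J\mid P_1)+\Delta(J\mid P_2))$.

Now we prove \eqref{concentrate}. Take any order on $R$, let $J=\{i:\zeta_i>\theta\}$, and let $P=R\setminus J$. By \eqref{thin}, $\Delta(P)=O(d)$. Reorder $R$ so that $J$ comes first, and let $J'$ be the set of $i\in P$ for which the new $\zeta_i$ exceeds $\theta$. Put $J^*=J\cup J'$, so that $|J^*|\leq2\Delta(R)/\theta$. By \eqref{thin} again,
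\[ \Delta(R)\leq\Delta(J)+\Delta(J'\mid R\setminus J')+O(d).\]
Apply \eqref{union} to $J'$, with $P_1=J$ and $P_2=P\setminus J'$. Here $\Delta(J)+\Delta(J'\mid P_1)=\Delta(J^*)$ and $\Delta(J'\mid P_2)\leq\Delta(P)=O(d)$. Then apply \eqref{top} to $J^*$. The result is
\[ \Delta(R)\leq O(\kappa)|J^*|+O_\kappa(\Delta_0(J^*)+d).\]
For small $\kappa$ the first term is at most $\Delta(R)/2$, and \eqref{concentrate} follows.

\step{Step 5: conclusion.} Take $\eps_1=1/(4C_1^2)$ and $s_0=2C_1\log|F|$, and let $\eta$ be small in terms of these. We show by induction on $|R|$ that $\Delta_0(R)\leq\eps_1|R|$ for all $R\subseteq I$. For $|R|\leq s_0$ this follows from Step 2, since $\pi_R(G_1)\supseteq T^R$. For larger $R$ use Step 4 with $\pi=\pi_R$, so that $\Delta(R)=\Delta_0(R)$. Adding one coordinate increases $\Delta_0$ by at most $\log|F|$, so $|J^*|\leq C_1(\eps_1|R|+\log|F|)<|R|$. The inductive hypothesis therefore applies to $J^*$, and \eqref{concentrate} gives
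\begin{equation}\label{absorb}
\Delta(R)\leq\tfrac14\Delta(R)+C_1d_\pi.
\end{equation}
By \eqref{local} this completes the induction.

Finally use Step 4 with $R=I$ and $\pi$ the identity. Again \eqref{absorb} holds, and so $\HH(X\mid XN)\geq\log|N|-O(D)$ by \eqref{global}. Some coset of $N$ thus contains at least $K^{-O(1)}|N|$ elements of $A^2$, and Proposition \ref{basics} (ii) finishes the proof.
\end{proof}

\emph{Proof of Theorem \ref{main}$'$ \textup{(ii)}.} We verify Definition \ref{good} with $k=2$. The argument combines quasirandomness \cite{gowers} with hypercontractivity after fixing some coordinates, in the spirit of \cite{keevash-lifshitz}. Let $\gamma$ be a small multiple of $\eps$; the constants $C$ may depend on it. Lemma \ref{sanders}, with $U=1$, gives $B\subseteq S$ and $V\subseteq A^2$ with $|V|\geq K^{-C}|A|$ and $\phi_B\geq K^{-2\gamma}$ on $V$. Apply Lemma \ref{dense} to $A^2$ and $V$, with $K^C$ in place of $K$. Restrict $V$ to the resulting coset, and translate it on the left into $G_1$. We still have $V^{-1}V\subseteq A^4$, and
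\begin{equation}\label{lower}
\|\nu*1_B\|_2\geq K^{-2\gamma}|B|^{1/2}\quad\text{for every probability measure $\nu$ on $V$.}
\end{equation}
By Proposition \ref{basics} (iii), $V$ meets at most $K^C|A|/|N|$ cosets of $N$. So there is a family $\mathcal X$ of at least $K^{-C}|A|/|N|$ cosets of $N$ in each of which $V$ has density at least $K^{-C}$.

For $x\in\mathcal X$ choose a maximal $J(x)\subseteq I$ such that some value $a_x\in F^{J(x)}$ is taken by a proportion at least $(\sqrt2/|T|)^{|J(x)|}$ of $V\cap x$. Let $\nu_x$ be uniform on the elements taking this value. Fixing these coordinates has multiplied the density by at least $2^{|J(x)|/2}$, so $|J(x)|\leq CD$. If $R$ is disjoint from $J(x)$, maximality shows that each value on $R$ has $\nu_x$-probability at most $(\sqrt2/|T|)^{|R|}$. Nontrivial irreducible representations of $T$ have dimension at least $2$. Hence, by Parseval's identity on $T^{R\setminus J(x)}$, we have
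\[ \|\nu_x*h\|_2^2\leq2^{-|R\setminus J(x)|/2}\|h\|_2^2\]
whenever $h\in\ell^2(G)$ lies in an isotypic component for the left action of $N$ whose representation is nontrivial exactly in the coordinates $R\subseteq I$. Since $\nu_x$ is a left translate of a measure on $N$, different isotypic components have orthogonal images.

Next choose a maximal $J_0\subseteq I$ such that, for some $a\in F^{J_0}$, a proportion at least $(8|F|)^{-|J_0|}$ of the $x\in\mathcal X$ have $J(x)\supseteq J_0$ and $(a_x)_{J_0}=a$. Then $|J_0|\leq CD$. Keep only these $x$, and let $\nu=\EE_x\nu_x$. All values of $\nu$ are at most $K^C/|A|$. For $R$ disjoint from $J_0$, maximality gives $\PP_x(R\subseteq J(x))\leq8^{-|R|}$, and so
\[ \EE_x2^{-|R\setminus J(x)|/2}\leq2^{-|R|/2}\Big(1+\frac{\sqrt2-1}8\Big)^{|R|}\leq(\tfrac34)^{|R|}.\]
Let $N_1=T^{I\setminus J_0}$ and let $\sigma$ be the measure on $N_1$ from Lemma \ref{sse}. On an isotypic component as above, $\sigma$ acts as the scalar $(\frac34)^{|R\setminus J_0|}$. Therefore
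\[ \|\nu*h\|_2^2\leq\EE_x\|\nu_x*h\|_2^2\leq\langle\sigma*h,h\rangle\qquad\text{for all }h\in\ell^2(G).\]

Put $\beta=K^{-6\gamma/c}$, with $c$ as in Lemma \ref{sse}. Let $B'$ be the union of the right cosets of $N_1$ in which $B$ has density at least $\beta$. Applying that lemma in each of the other cosets gives $\|\nu*1_{B\setminus B'}\|_2^2\leq K^{-6\gamma}|B|$. By \eqref{lower},
\[ \|\nu*1_{B'}\|_2^2\geq K^{-5\gamma}|B|\geq K^{-5\gamma}\beta|B'|.\]
In other words, $\phi_{B'}$ has mean at least $K^{-O(\gamma)}$ with respect to $\tilde\nu*\nu$.

This measure is supported on $A^4\cap G_2$, where $G_2$ is the subgroup of $G_1$ trivial on $J_0$. So $\phi_{B'}\geq K^{-O(\gamma)}$ at $K^{-C}|A|$ or more points of the approximate group $A^4\cap G_2$. Now $G_2/N_1\in\CC(\cS')$, and $\phi_{B'}$ is constant on cosets of $N_1$ in $G_2$. Corollary \ref{lift}, with $\gamma$ in place of $\eps$, gives a subgroup $L$ with $N_1\leq L\leq G_2$ and $|L|\geq K^{-C}|A|$, on which $\phi_{B'}$ has mean at least $K^{-O(\gamma)}$. By Lemma \ref{overlap} (ii), $B'$ has density at least $K^{-O(\gamma)}$ in some coset $Lb$. That coset is a union of right cosets of $N_1$, so $B$, and hence $S$, has density at least $\beta K^{-O(\gamma)}\geq K^{-\eps}$ in it. This completes the proof of Theorem \ref{main}$'$, and with it that of Theorem \ref{main}.\qed

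\medskip
\emph{Deduction of Corollary \ref{homs}.} The group $G_1\times G_2$ has type $(\ell,m,F)$. By Cauchy--Schwarz, the equation $b_1b_2=b_3b_4$ has at least $|G_1|^3/K^2$ solutions in the graph of $f$. By Proposition \ref{basics} (v) and Theorem \ref{main}, some coset $(a,b)H$ of a subgroup with $|H|\leq K^C|G_1|$ contains at least $K^{-C}|G_1|$ points of the graph. Let $L$ and $H_1$ be the two projections of $H$, and let $H_0=\{h:(1,h)\in H\}$. Then $|L|\geq K^{-C}|G_1|$, so $|H_0|=|H|/|L|\leq K^{2C}$. The map $\theta(x)=\{h:(x,h)\in H\}$ is the required homomorphism.\qed

\begin{thebibliography}{99}

\bibitem{arikan} E. Ar\i kan, \emph{Channel polarization: a method for constructing capacity-achieving codes for symmetric binary-input memoryless channels}, IEEE Trans. Inform. Theory \textbf{55} (2009).

\bibitem{bergman-lenstra} G. M. Bergman and H. W. Lenstra, \emph{Subgroups close to normal subgroups}, J. Algebra \textbf{127} (1989).

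\bibitem{bg} E. Breuillard and B. Green, \emph{Approximate groups, II: the solvable linear case}, Q. J. Math. \textbf{62} (2011).

\bibitem{bgt} E. Breuillard, B. Green and T. Tao, \emph{The structure of approximate groups}, Publ. Math. IH\'ES \textbf{116} (2012).

\bibitem{bgt-survey} E. Breuillard, B. Green and T. Tao, \emph{Small doubling in groups}, arXiv:1301.7718.

\bibitem{emps} S. Eberhard, B. Murphy, L. Pyber and E. Szab\'o, \emph{Growth in linear groups}, arXiv:2107.06674.

\bibitem{gill-helfgott} N. Gill and H. A. Helfgott, \emph{Growth in solvable subgroups of $\mathrm{GL}_r(\mathbb{Z}/p\mathbb{Z})$}, Math. Ann. \textbf{360} (2014).

\bibitem{gowers} W. T. Gowers, \emph{Quasirandom groups}, Combin. Probab. Comput. \textbf{17} (2008).

\bibitem{ggmt1} W. T. Gowers, B. Green, F. Manners and T. Tao, \emph{On a conjecture of Marton}, Ann. of Math. \textbf{201} (2025).

\bibitem{ggmt2} W. T. Gowers, B. Green, F. Manners and T. Tao, \emph{Marton's conjecture in abelian groups with bounded torsion}, arXiv:2404.02244.

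\bibitem{gmt} B. Green, F. Manners and T. Tao, \emph{Sumsets and entropy revisited}, Random Structures Algorithms \textbf{66} (2025).

\bibitem{hrushovski} E. Hrushovski, \emph{Stable group theory and approximate subgroups}, J. Amer. Math. Soc. \textbf{25} (2012).

\bibitem{jkr} Y. Jing, Z. Kong and S. Roy, \emph{Projection and fibering in groups of bounded exponent}, arXiv:2609.13021.

\bibitem{keevash-lifshitz} P. Keevash and N. Lifshitz, \emph{Sharp hypercontractivity for symmetric groups and its applications}, arXiv:2307.15030.

\bibitem{kelley-meka} Z. Kelley and R. Meka, \emph{Strong bounds for 3-progressions}, Proc. 64th IEEE FOCS (2023).

\bibitem{neumann} H. Neumann, \emph{Varieties of groups}, Springer, 1967.

\bibitem{odonnell} R. O'Donnell, \emph{Analysis of Boolean functions}, Cambridge University Press, 2014.

\bibitem{raghavan} R. Raghavan, \emph{Improved bounds for the Freiman--Ruzsa theorem}, arXiv:2512.11217.

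\bibitem{sanders} T. Sanders, \emph{On a nonabelian Balog--Szemer\'edi-type lemma}, J. Aust. Math. Soc. \textbf{89} (2010).

\bibitem{schlichting} G. Schlichting, \emph{Operationen mit periodischen Stabilisatoren}, Arch. Math. \textbf{34} (1980).

\bibitem{tao-product} T. Tao, \emph{Product set estimates for non-commutative groups}, Combinatorica \textbf{28} (2008).

\bibitem{tao-solvable} T. Tao, \emph{Freiman's theorem for solvable groups}, Contrib. Discrete Math. \textbf{5} (2010).

\bibitem{tointon} M. C. H. Tointon, \emph{Polylogarithmic bounds in the nilpotent Freiman theorem}, Math. Proc. Cambridge Philos. Soc. \textbf{170} (2021).

\end{thebibliography}
\end{document}
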